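# Choquet–Deny property of singular random walks on a nilpotent Lie group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Choquet–Deny theorem fails on every simply connected nilpotent Lie group of step at least three. The counterexample is symmetric and has finite logarithmic moments of every order less than one, while a logarithmic moment of order one is sufficient for the theorem to hold. For compactly supported irreducible laws, with no assumption of density, all nonnegative harmonic functions are shown to be mixtures of exponentials. The positive results combine a ratio limit theorem along the center with large deviation estimates.

## 1. Introduction

Let $\mu$ be a probability measure on a locally compact group $G$. A function $f$ is *harmonic* if
$$f(g)=\int f(gx)\,\mu(dx)\qquad\text{for all }g\in G .$$
Choquet and Deny [4] proved that if $G$ is abelian and the support of $\mu$ generates a dense subgroup, then every bounded continuous harmonic function is constant. Deny [6] showed that the nonnegative ones are mixtures of exponentials. No regularity or moment of $\mu$ is needed for these results.

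For discrete nilpotent groups, the bounded case is due to Dynkin and Malyutov [7] and the nonnegative case to Margulis [14]; see Benoist [2] for walks which are not irreducible. Frisch, Hartman, Tamuz and Vahidi Ferdowsi [9] determined all countable groups on which the Choquet–Deny theorem holds.

Nilpotent Lie groups are harder, because $\mu$ may have neither atoms nor a density. Guivarc'h [10] proved the Choquet–Deny theorem for measures with a finite moment of some positive order, and Bénard and Breuillard [1] gave a new proof under stronger moment assumptions. In step two no moment is needed [10, 15]. Raugi [15] stated the theorem for all nilpotent groups and all measures, but his argument is complete only in step two. To our knowledge the general case has remained open; see the discussions in [13, 1]. For nonnegative functions, Conze and Guivarc'h [5] extended the theorem of Margulis to measures with a density. Their method needs a pointwise Harnack inequality, which singular measures do not provide.

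We prove that the moment condition cannot be removed, we find its critical order, and we remove the density assumption for nonnegative functions.

For the positive results we adapt the method of Ignatiouk-Robert and Loree [12] for killed walks in a quadrant. There, a Bernoulli part decomposition (after Foley and McDonald [8]) makes the Green function almost translation invariant up to an exponentially small error. Twisting and large deviation estimates then show that all the relevant quantities are subexponential, so that this error is negligible. We apply this scheme to translations by the center.

Throughout, $G$ is a simply connected nilpotent Lie group of step $s$, identified with its Lie algebra by the exponential map and endowed with a norm $\|\cdot\|$. We write $\pi:G\to G/[G,G]=\mathbb R^d$ for the projection and set
$$\varphi(a)=\int e^{a\cdot\pi(x)}\mu(dx),\qquad a\in\mathbb R^d .$$
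The following hypotheses will be used.

- **(H1)** The support of $\mu$ generates a dense subgroup of $G$.
- **(H2)** $\liminf_{t\to\infty}\ t\,\mu(\log\|x\|>t)=0$.
- **(H3)** The support of $\mu$ is compact and generates a dense subsemigroup of $G$.

**Theorem 1.**

*(i) Under (H1) and (H2), every bounded continuous harmonic function is constant.*

*(ii) If $s\ge3$, there is a symmetric probability measure $\mu$ on $G$ which satisfies (H1) and*
$$\mu(\log\|x\|>t)\le C\,\frac{(\log t)^2}{t}\qquad (t\ge2),\tag{1.1}$$
*and which has a nonconstant bounded smooth harmonic function.*

Thus finiteness of $\int\log^\alpha(2+\|x\|)\,\mu(dx)$ suffices for $\alpha=1$, while in step at least three finiteness for all $\alpha<1$ does not. Part (i) is a short refinement of the theorem of Guivarc'h. The main point is part (ii), which shows that (i) is sharp and that the general statement of [15] is false. We do not decide what happens in the gap, a factor $(\log t)^2$, between (H2) and (1.1).

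**Corollary 1.1.** *The Choquet–Deny theorem holds on $G$ for all measures satisfying (H1) if and only if $s\le2$.*

**Theorem 2.** *Under (H3), every nonnegative continuous harmonic function has the form*
$$h(g)=\int_{\{\varphi=1\}}e^{a\cdot\pi(g)}\,\rho(da)$$
*for a finite positive measure $\rho$.*

Section 2 outlines the arguments and Section 3 collects some tools. The ratio limit theorem is proved in Section 4 and the large deviation estimates in Section 5. They are combined in Section 6. Section 7 constructs the counterexample and is independent of Sections 4–6. The proofs are completed in Section 8.

## 2. Bernoulli parts and subexponential scales: a sketch of proofs

Let $Z$ be the last nontrivial term of the lower central series. For the positive results, it is enough to show that harmonic functions are $Z$-invariant and then pass to $G/Z$.

(1) We may assume that the walk stays put with probability at least $1/2$. This Bernoulli choice, together with the fact that commutators generate $Z$, makes the walk a strict contraction in $L^2$ on functions oscillating along $Z$. After $n$ steps their norm is exponentially small.

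(2) Under (H2), along a sequence of times $n$, the walk stays in a set of volume $e^{\varepsilon n}$ with $\varepsilon$ arbitrarily small. The exponential gain therefore survives in $L^1$, and Theorem 1(i) follows.

(3) A nonnegative harmonic function may grow exponentially. We sort the trajectories by their coarse projection to $\mathbb R^d$ and twist the walk along each piece. Large deviation estimates show that the growth of the function is at most the cost of the trajectory, up to a factor $e^{\varepsilon n}$. The gain of (1) is again decisive.

(4) For Theorem 1(ii), we let the walk make, before time $n$, a jump large enough to separate all words of length $n$. Reading the later increments from a very large jump is an idea of [9]. It cannot work on a discrete nilpotent group, where words with repeated letters can differ by a central element. We use a measure carried by Cantor sets, so that letters do not repeat at the relevant resolution. In step at least three, two distinct words without repeated letters generically differ by a noncentral element, and conjugation by a large jump detects this.

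## 3. Preliminary results

Let $\mathfrak g_1\supset\dots\supset\mathfrak g_s=Z$ be the lower central series. Choose complements $\mathfrak g_i=\mathfrak m_i\oplus\mathfrak g_{i+1}$, and write $x^{(i)}$ for the component of $x$ in $\mathfrak m_i$, so that $\pi(x)=x^{(1)}$. We take for $\|\cdot\|$ the maximum norm in a basis adapted to this decomposition, and put $p=\dim G$. Lebesgue measure is a two-sided Haar measure, $x^{-1}=-x$, and $zx=z+x$ for $z\in Z$. The identity is denoted by $e$, and $S_n=X_1\cdots X_n$ is the random walk with law $\mu^n$.

By the Baker–Campbell–Hausdorff formula in Dynkin's form, $x_1\cdots x_n$ is a linear combination of brackets of length at most $s$, with coefficients bounded in terms of $s$. It is therefore a polynomial map of degree at most $s$. If $R\ge1$ and all $\|x_i\|,\|y_i\|\le R$, then
$$\|x_1\cdots x_n\|\le C_0(nR)^s,\qquad \|x_1\cdots x_n-y_1\cdots y_n\|\le C_0(nR)^s\max_i\|x_i-y_i\|.\tag{3.1}$$
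Let $V=\{\|x\|\le1\}$, and let $|g|$ be the word length of $g\in G$ with respect to $V$. Guivarc'h [10] proved that
$$|g|\le C\Big(1+\max_i\|g^{(i)}\|^{1/i}\Big).\tag{3.2}$$

The iterated commutator $\gamma(x_1,\dots,x_s)=[x_1,[x_2,\dots,x_s]]$ is a multilinear function of $\pi(x_1),\dots,\pi(x_s)$ whose values span $Z$. For $s=1$ we put $\gamma(x)=x$.

**Lemma 3.1.** *A closed subgroup $H$ with $\pi(H)$ dense is equal to $G$.*

*Proof.* By continuity, $H$ contains all values of $\gamma$. These are stable under real multiples and span $Z$, so $H\supset Z$. Apply induction to $H/Z$. ∎

**Lemma 3.2.** *Let $(g_j)$ and $(g'_j)$, $0\le j\le J$, be two sequences in $G$ whose starting points and increments $g_{j-1}^{-1}g_j$, $g_{j-1}'^{-1}g'_j$ have norm at most $L$. If $\|\pi(g_j)-\pi(g'_j)\|\le L$ for all $j$, then*
$$|g_J'^{-1}g_J|\le C_L(1+J)^{1-1/s}.$$

*Proof.* Put $w_j=g_j'^{-1}g_j$. Then $w_j=x'^{-1}w_{j-1}x$, where $x,x'$ are the increments. We claim that $\|w_j^{(i)}\|\le C_L(1+j)^{i-1}$. For $i=1$ this is assumed.

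Give weight $l$ to the coordinates in $\mathfrak m_l$. The difference $w_j^{(i)}-w_{j-1}^{(i)}$ is a polynomial in $x,x',w_{j-1}$ of weight at most $i$, and it vanishes when $x=x'=e$. Each monomial thus has weight at most $i-1$ in $w_{j-1}$, and is $O((1+j)^{i-2})$ by induction on $i$. Summing over $j$ proves the claim, and (3.2) concludes. ∎

We use the Remez inequality of Brudnyi and Ganzburg [3]. If $P$ is a real polynomial of degree at most $s$, $Q\subset\mathbb R^q$ is a convex body and $E\subset Q$ has positive volume, then
$$\sup_Q|P|\le\Big(\frac{4q\operatorname{vol}Q}{\operatorname{vol}E}\Big)^s\sup_E|P|.\tag{3.3}$$

Fix an even real function $K$ on $Z$ whose Fourier transform is compactly supported, equal to $1$ near $0$, and of Gevrey class $3/2$ (see [11] for such cutoffs). Then
$$|K(z)|+\|\nabla K(z)\|\le Ce^{-c_1\|z\|^{2/3}}.\tag{3.4}$$
Put $K_r(z)=r^{\dim Z}K(rz)$. A *test kernel* is a function $u=K_r-K_{r'}$ with $r,r'>0$. Its Fourier transform is supported in a compact set $\Omega\not\ni0$.

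For a function $\psi$ on $G$ and a finite measure $\rho$ we write
$$\psi*\rho(g)=\int\psi(gx^{-1})\rho(dx),\qquad u*\psi(g)=\int_Zu(z)\psi(z^{-1}g)\,dz .$$
These two operations commute. If $f$ is harmonic, then $\int(\psi*\mu^n)f=\int\psi f$ whenever $f$ is bounded and $\psi\in L^1$, or $f\geq0$ and $\int|\psi|f<\infty$.

Replacing $\mu$ by $(\delta_e+\mu)/2$ changes neither the harmonic functions, nor the hypotheses, nor the set $\{\varphi=1\}$. *In Sections 4–6 we assume that $\mu(\{e\})\ge1/2$.*

## 4. Ratio limit theorem along the center

Let $L^2_\Omega$ be the space of functions in $L^2(G)$ whose Fourier transform in the $Z$ variable vanishes outside $\Omega$. It is stable under right translations. If $s\ge2$, it is also stable under multiplication by bounded functions of $\pi(g)$. The commutator argument in the next proof is of a classical kind; compare [10, 1].

**Proposition 4.1.** *Assume (H1). For every compact $\Omega\not\ni0$ and every $\kappa\in(0,1]$ there is $c\in(0,1)$ such that*
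$$\|\psi*\rho\|_2\le(1-c)\|\psi\|_2$$
*for all $\psi\in L^2_\Omega$ and all probability measures $\rho\ge\kappa\mu$.*

*Proof.* Let $\sigma$ be the law of $\gamma(X_1,\dots,X_s)$, and put
$$q(\xi)=\int|1-e^{i\xi\cdot z}|^2\,\sigma(dz).$$
If $q(\xi)=0$, then $e^{i\xi\cdot\gamma}=1$ on $(\operatorname{supp}\mu)^s$. This function is a continuous character in each variable, so by (H1) it equals $1$ everywhere, which forces $\xi=0$. Hence the continuous function $q$ has a positive minimum on $\Omega$.

Put $\Delta(x)=\|\psi*\delta_x-\psi\|_2$. This function is symmetric and subadditive, so $\Delta(\gamma(x_1,\dots,x_s))\le4^s\sum_i\Delta(x_i)$. By Plancherel's formula in the $Z$ variable,
$$\big(\min_\Omega q\big)\|\psi\|_2^2\le\int\Delta^2\,d\sigma\le 16^ss^2\int\Delta^2\,d\mu .$$
On the other hand, since $\mu(\{e\})\ge1/2$,
$$\|\psi\|_2^2-\|\psi*\mu\|_2^2=\frac12\iint\|\psi*\delta_x-\psi*\delta_y\|_2^2\,\mu(dx)\mu(dy)\ge\frac14\int\Delta^2\,d\mu .$$
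This proves the statement for $\rho=\mu$. In general,
$$\|\psi*\rho\|_2\le(1-\kappa)\|\psi\|_2+\kappa\|\psi*\mu\|_2.\qquad∎$$

**Proposition 4.2.** *Assume (H1), and either (H2) or $s=2$. If $u$ is a test kernel, $\zeta\in C_c(G)$ and $\psi=u*\zeta$, then $\|\psi*\mu^n\|_1\to0$.*

*Proof.* The norm is nonincreasing in $n$, so a subsequence suffices. Note that $\psi\in L^1\cap L^2_\Omega$.

Assume (H2), and let $\varepsilon>0$. Choose $t_j\to\infty$ with $t_j\,\mu(\log\|x\|>t_j)\to0$, and let $n=\lceil t_j/\varepsilon\rceil$. With probability tending to one, $X_1,\dots,X_n$ have norm at most $e^{\varepsilon n}$. Let $B_n$ be the ball of radius $C_0((n+1)e^{\varepsilon n})^s$. By (3.1), $\mathbb P(gS_n\notin B_n)\to0$ for each $g$. By Proposition 4.1,
$$\|\psi*\mu^n\|_1\le(\operatorname{vol}B_n)^{1/2}(1-c)^n\|\psi\|_2+\int|\psi(g)|\,\mathbb P(gS_n\notin B_n)\,dg .$$
Both terms tend to zero if $\varepsilon$ is small.

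Now let $s=2$. Exchanging $X_{2i-1}$ and $X_{2i}$ preserves the law of the increments and changes the product by the central element $z_i=[X_{2i-1},X_{2i}]$. Hence
$$\mu^{2n}=\mathbb E\,[\beta_1*\cdots*\beta_n*\delta_{Y_n}],\qquad \beta_i=\tfrac12(\delta_e+\delta_{z_i}),$$
with $Y_n=X_2X_1\cdots X_{2n}X_{2n-1}$. By compactness of $\Omega$, there are $R,c'>0$ such that $\int_{\|z\|\le R}|1-e^{i\xi\cdot z}|^2\sigma(dz)\ge c'$ on $\Omega$.

Let $v_n$ be the convolution on $Z$ of $u$ with those $\beta_i$, $i\le n$, for which $\|z_i\|\le R$. Then
$$\|\psi*\mu^{2n}\|_1\le\|\zeta\|_1\,\mathbb E\|v_n\|_1,\qquad \mathbb E\|v_n\|_2^2\le(1-c'/4)^n\|u\|_2^2 .$$
The integral of $|v_n|$ outside the ball of radius $(R+1)n$ is at most $\int_{\|z\|>n}|u|$. The Cauchy–Schwarz inequality on that ball gives $\mathbb E\|v_n\|_1\to0$. ∎

## 5. Large deviation results

In this section and the next we assume (H3) and $s\ge2$. Let $\mathcal H$ be the cone of positive Radon measures $\nu$ such that
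$$\nu(A)=\int\nu(Ax)\,\mu(dx)\qquad\text{for all Borel sets }A .$$
It contains $h(g)\,dg$ for every nonnegative continuous harmonic $h$. It is stable under the left translations $(g\nu)(A)=\nu(g^{-1}A)$. For $\nu\in\mathcal H$ put $M(g)=\nu(gV)$.

### 5.1. Harnack inequality at unit scale

**Lemma 5.1.** *There is $C$ such that $\nu(gV^r)\le e^{Cr}M(g)$ for all $\nu\in\mathcal H$, $g\in G$ and integers $r\ge1$. In particular, $M(gx)\le e^{C(1+|x|)}M(g)$.*

*Proof.* Let $O$ be a symmetric open neighborhood of $e$ with $O^2\subset V$. For each $y\in G$, (H3) gives $n$ with $\mu^n(Oy)>0$. If $x\in Oy$ then $Oy\subset Vx$, and therefore
$$M(g)=\int\nu(gVx)\,\mu^n(dx)\ge\mu^n(Oy)\,\nu(gOy).$$
By a finite covering, $\nu(gA)\le C_AM(g)$ for each compact set $A$. Choose a finite set $F$ with $V^2\subset FV$. Then $V^r\subset F^{r-1}V$, and $M(gf)\le CM(g)$ for $f\in F$. The lemma follows by iteration. ∎

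### 5.2. Growth along a prescribed direction

By (H3), the projected support is contained in no closed half-space bounded by a hyperplane through $0$. Thus $\varphi$ tends to infinity at infinity. For $0<\eta\le1$, define
$$D=\{a:\varphi(a)\le1+\eta\},\qquad\lambda(b)=\max_{a\in D}a\cdot b,\qquad\mu_a(dx)=\varphi(a)^{-1}e^{a\cdot\pi(x)}\mu(dx).$$
The set $D$ is compact and convex. Since $\varphi(0)<1+\eta$, the gradient of $\varphi$ does not vanish on $\partial D$.

**Proposition 5.1.** *There is $C=C(\eta)$ such that for all $\nu\in\mathcal H$, $g\in G$ and $b\in\mathbb Z^d$, one can find $x\in G$ with $\pi(x)=b$, $|x|\le C(1+\|b\|)$ and*
$$M(gx)\le\exp\big(\lambda(b)+C(1+\|b\|)^{1-1/s}\big)\,M(g).$$

*Proof.* For $b=0$ take $x=e$. Otherwise let $a\in\partial D$ maximize $a\cdot b$. The mean $v=\nabla\varphi(a)/\varphi(a)$ of $\pi(x)$ under $\mu_a$ is a positive multiple of $b$, and its norm is bounded above and below. Let $N=\lfloor\|b\|/\|v\|\rfloor$ and
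$$E=\{x\in\operatorname{supp}\mu^N:\ \|\pi(x)-b\|\le C(1+\|b\|)^{1/2}\}.$$
For large $C$, Chebyshev's inequality gives $\mu_a^N(E)\ge1/2$. Undoing the twist and using $\varphi(a)\ge1$, we get
$$\mu^N(E)\ge\exp\big(-\lambda(b)-C'(1+\|b\|)^{1/2}\big).\tag{5.1}$$

Let $x\in\operatorname{supp}\mu^N$ and $y\in V$. Apply Lemma 3.2 to a path of $N$ bounded steps from $e$ to $x^{-1}$ and to its left translate by $y$. This gives $xyx^{-1}\in V^r$ with $r\le C(1+N)^{1-1/s}$. Hence $gxV\subset gV^rx$, and
$$\int M(gx)\,\mu^N(dx)\le\int\nu(gV^rx)\,\mu^N(dx)=\nu(gV^r)\le e^{Cr}M(g).\tag{5.2}$$
By (5.1) and (5.2), some $x\in E$ satisfies the required bound on $M(gx)$.

Finally, multiply $x$ on the right by the element $b-\pi(x)$ of $\mathfrak m_1$. Its word length is $O((1+\|b\|)^{1/2})$, so Lemma 5.1 shows that the bound is preserved with a larger constant. ∎

## 6. Principal part of the convolution equation

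For $\nu\in\mathcal H$ and a function $u$ on $Z$, put $u*\nu=\int u(z)\,z\nu\,dz$. By (3.2), $|z|\le C(1+\|z\|^{1/2})$ on $Z$. Hence, by Lemma 5.1, $u*\nu$ is a signed Radon measure whenever $u$ decays as in (3.4), with any positive constant in the exponent.

**Proposition 6.1.** *For every $\nu\in\mathcal H$ one has $K*\nu=\nu$.*

*Proof.* It suffices to prove that $u*\nu=0$ for every test kernel $u$. Indeed, this gives $K*\nu=K_r*\nu$, and $K_r*\nu\to\nu$ vaguely as $r\to\infty$.

Let $\zeta,\zeta'\in C_c(G)$ be nonnegative, and set
$$\psi=u*\zeta,\qquad h(g)=\int\zeta'(yg^{-1})\,\nu(dy).$$
The function $h$ is nonnegative, continuous and harmonic, and $h(g)\le Ce^{C|g|}$. Thus $\int(|u|*\zeta)h<\infty$. Moreover $\int\psi h$ is the integral of $\zeta'*\zeta$ against $u*\nu$. We must therefore show that $\int\psi h=0$.

On the compact set $\{\varphi\le2\}$ we have $\mu_a\ge\kappa\mu$ for some $\kappa>0$. Let $c$ be given by Proposition 4.1. Choose $\eta\in(0,1]$ and $\theta>0$ with $(1+\eta)(1-c)\le e^{-\theta}$. Let $m\ge2$ be an integer, to be fixed below, and let $n=Jm$ with $J\to\infty$. Constants denoted by $C$ do not depend on $m$ or $J$.

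*Decomposition.* For $b\in\mathbb Z^d$, let $\mathbf 1_b$ be the indicator of $\{g:\pi(g)\in b+[0,1)^d\}$. For $\mathbf b=(b_0,\dots,b_J)$, define $T_{\mathbf b}\psi=\psi_J$ by
$$\psi_0=\mathbf 1_{b_0}\psi,\qquad\psi_j=\mathbf 1_{b_j}\cdot(\psi_{j-1}*\mu^m).$$
These operators are positive, commute with convolution by $u$, and satisfy $\sum_{\mathbf b}T_{\mathbf b}\psi=\psi*\mu^n$.

Let $E_{\mathbf b}$ be the set of endpoints $g_J$ of the sequences with
$$g_0\in\operatorname{supp}\zeta,\qquad g_{j-1}^{-1}g_j\in\operatorname{supp}\mu^m,\qquad\pi(g_j)\in b_j+[0,1)^d .$$
Then $T_{\mathbf b}\zeta$ vanishes outside $E_{\mathbf b}$. We only need to consider the at most $C(Cm)^{dJ}$ sequences $\mathbf b$ for which $E_{\mathbf b}$ is nonempty. Put
$$I(\mathbf b)=\sum_{j=1}^J\lambda(b_j-b_{j-1}),\qquad \Pi_{\mathbf b}=\{zg:\ z\in Z,\ |z|\le\sqrt n,\ g\in E_{\mathbf b}\}.$$

*Twisting.* Let $a\in D$ maximize $a\cdot(b_j-b_{j-1})$, and put $e_a=e^{a\cdot\pi}$. Then
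$$e_a\cdot(\psi_{j-1}*\mu^m)=\varphi(a)^m\,(e_a\psi_{j-1})*\mu_a^m ,$$
and $e_a\psi_{j-1}\in L^2_\Omega$. Proposition 4.1 yields
$$\|\psi_j\|_2\le Ce^{-\lambda(b_j-b_{j-1})-\theta m}\|\psi_{j-1}\|_2.$$
Consequently,
$$\|T_{\mathbf b}\psi\|_2\le C^Je^{-I(\mathbf b)-\theta n}\|\psi\|_2.\tag{6.1}$$

*The size of $h$ on $\Pi_{\mathbf b}$.* Start from $g_0'=b_0\in\mathfrak m_1$ and apply Proposition 5.1 $J$ times. We obtain points $g'_j$ with $\pi(g'_j)=b_j$, increments of word length at most $Cm$, and
$$M(g'_J)\le C\exp\big(I(\mathbf b)+CJm^{1-1/s}\big).$$
Let $(g_j)$ be a sequence as in the definition of $E_{\mathbf b}$, and let $y\in\operatorname{supp}\zeta'$. Lemma 3.2 applies to $(yg_j)$ and $(g'_j)$, with $L$ depending on $m$ but not on $J$ or $\mathbf b$. Hence $(\operatorname{supp}\zeta')\,\Pi_{\mathbf b}\subset g'_JV^r$ with $r=o(n)$, uniformly in $\mathbf b$. By Lemma 5.1,
$$\sup_{\Pi_{\mathbf b}}h\le\exp\big(I(\mathbf b)+CJm^{1-1/s}+o(n)\big).\tag{6.2}$$

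*Conclusion.* The set $\Pi_{\mathbf b}$ lies in $V^{Cn}$, so its volume is polynomially bounded in $n$. The terms $I(\mathbf b)$ in (6.1) and (6.2) cancel, and the Cauchy–Schwarz inequality gives
$$\sum_{\mathbf b}\int_{\Pi_{\mathbf b}}|T_{\mathbf b}\psi|\,h\le\exp\big(-\theta n+CJ(\log m+m^{1-1/s})+o(n)\big).$$
We fix $m$ so large that the right-hand side tends to zero.

Let $u_n=|u|\,\mathbf 1_{\{|z|>\sqrt n\}}$. Outside $\Pi_{\mathbf b}$ we have $|T_{\mathbf b}\psi|\le u_n*T_{\mathbf b}\zeta$. Thus the remaining part is at most
$$\int(u_n*\zeta*\mu^n)\,h=\int(u_n*\zeta)\,h,$$
which tends to zero by dominated convergence. Since $\int\psi h=\int(\psi*\mu^n)h$ for every $n$, this integral vanishes. ∎

## 7. A random walk which remembers its starting point

In this section $s\ge3$, and we construct the measure of Theorem 1(ii).

### 7.1. Construction

We choose first a large integer $\Lambda\ge4s(2s+1)$, and then a large number $A$. For $k\ge1$, put
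$$B=\Lambda^3,\qquad N_k=(k+3)\Lambda^k,\qquad R_k=\exp(Ak^2\Lambda^k),\qquad\varepsilon_{k+1}=R_k^{-2s}.$$
For large $A$ we have $\sum_{j>k}\varepsilon_j\le2\varepsilon_{k+1}\le1$, and
$$2C_0(4N_kR_k)^s\,\varepsilon_{k+1}\le2^{-k}\qquad(k\ge1).\tag{7.1}$$

The *letters of rank $k$* are the elements of
$$\mathcal A_k=\{(\ell,\omega_1,\dots,\omega_k):\ 1\le\ell\le k,\ 1\le\omega_i\le B\}.$$
A letter of rank $k$ is *new* if $\ell=k$, and *old* otherwise. An old letter $a$ has a parent $\bar a\in\mathcal A_{k-1}$, obtained by deleting its last digit.

Let $(U_a)$ be independent uniform points of the cube $V$, indexed by the letters of all ranks. For $a\in\mathcal A_k$, define $x_a\in G$ by
$$x_a=R_kU_a\quad\text{if $a$ is new},\qquad x_a=x_{\bar a}+\varepsilon_kU_a\quad\text{if $a$ is old}.$$
Then $\|x_a\|\le2R_k$.

A *label* is a triple $\tau=(\varsigma,\ell,\omega)$, made of a sign $\varsigma=\pm1$, a *level* $\ell\ge1$ and an infinite sequence of digits $\omega\in\{1,\dots,B\}^{\mathbb N}$. For $k\ge\ell$, it determines the letter $\tau|k=(\ell,\omega_1,\dots,\omega_k)$. Define
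$$x_\tau=\varsigma\lim_{k\to\infty}x_{\tau|k}.$$
Then
$$\|x_\tau\|\le2R_\ell,\qquad\|x_\tau-\varsigma x_{\tau|k}\|\le2\varepsilon_{k+1}\quad(k\ge\ell).\tag{7.2}$$

A *random label* has independent components: the sign and the digits are uniform, and $\mathbb P(\ell>k)=\Lambda^{-k}$. For a fixed realization of $(U_a)$, let $\mu$ be the law of $x_\tau$ when $\tau$ is a random label.

**Lemma 7.1.** *The measure $\mu$ is symmetric and satisfies (1.1). For almost every $(U_a)$, it satisfies (H1).*

*Proof.* Symmetry follows from $x^{-1}=-x$. For large $t$, let $k$ be the largest integer with $\log(2R_k)\le t$. Then $k\le C\log t$ and $t\le Ck^2\Lambda^k$. By (7.2),
$$\mu(\log\|x\|>t)\le\Lambda^{-k}\le C(\log t)^2/t .$$

The map $\tau\mapsto x_\tau$ is continuous and the law of a random label has full support, so every $x_\tau$ lies in $\operatorname{supp}\mu$. Fix $d+1$ labels of distinct levels. As functions of $(U_a)$, the corresponding points are independent and have densities. By Kronecker's theorem, their projections almost surely generate a dense subgroup of $\mathbb R^d$. Lemma 3.1 gives (H1). ∎

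### 7.2. Separation of words

A *simple word of rank $k$* is a sequence $w=a_1^{\varsigma_1}\cdots a_n^{\varsigma_n}$, with $0\le n\le N_k$, signs $\varsigma_i$, and pairwise distinct letters $a_i\in\mathcal A_k$. Its *tail* is the suffix beginning with its first new letter; the tail is empty if there is no new letter. If a value $y_a\in G$ is assigned to each letter, $w(y)$ denotes the corresponding product in $G$.

**Proposition 7.1.** *If $A$ is large enough, then with probability at least $1/2$ the points $(x_a)$ have the following property. For every $k$ and all simple words $w,w'$ of rank $k$ with different tails,*
$$\|w'(x)\,w(x)^{-1}\|\ge3.\tag{7.3}$$

The assumption $s\ge3$ is used only in the following lemma.

**Lemma 7.2.** *There are $c_0,R_0>0$, depending only on $G$, with the following property. If $w,w'$ are simple words of the same rank with different tails and $R\ge R_0$, then there is an assignment $y$ with $\|y_a\|\le1$ for old letters, $\|y_a\|\le R$ for new letters, and*
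$$\|w'(y)w(y)^{-1}\|\ge c_0R .$$

*Proof.* Since $s\ge3$, the quotient of $G$ by its center is not abelian. Fix $\alpha,\beta\in V$ whose images in this quotient do not commute. Letters to which no value is assigned below receive the value $e$.

Suppose that some new letter $a$ has different exponents, in $\{0,\pm1\}$, in $w$ and $w'$. Taking $y_a$ of norm $R$ gives a product of norm $R$ or $2R$.

Otherwise the two words contain the same new letters with the same signs. They contain at least one, since their tails differ. Let $a$ be the first new letter of $w$, and write
$$w=w_1a^\varsigma w_2,\qquad w'=w_1'a^\varsigma w_2' .$$
If $w_2=w_2'$, then $a^\varsigma w_2$ contains all the new letters of $w'$. Since $w'$ is simple, $w_1'$ then contains none, and the tails coincide. Hence $w_2\ne w_2'$.

As these two words have no repeated letters, one of two cases occurs. Either some letter $b$ has different exponents in $w_2$ and $w_2'$, and we set $y_b=\alpha$. Or all exponents agree and two letters $b,b'$ appear in opposite orders, and we set $y_b=\alpha$, $y_{b'}=\beta$. In both cases $\chi=w_2'(y)w_2(y)^{-1}$ is not central.

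Choose a unit vector $\xi$, depending only on $\chi$, whose Lie bracket with $\chi$ is nonzero. Put $y_a=\varsigma t\xi$. Then
$$w'(y)w(y)^{-1}=w_1'(y)\cdot\big(e^{t\operatorname{ad}\xi}\chi\big)\cdot w_1(y)^{-1}.$$
This is a nonconstant polynomial function of $t$. Each of $w_1(y)$, $w_1'(y)$, $w_2(y)$, $w_2'(y)$ is a product of at most two of the elements $\alpha^{\pm1},\beta^{\pm1}$. So only finitely many such polynomials occur, over all ranks and all words. Their norms are at least $c_0t$ for $t\ge R_0$, and we take $t=R$. ∎

*Proof of Proposition 7.1.* Fix $k,w,w'$, and condition on the variables $U_a$ of rank less than $k$. The values $x_a$ of the letters occurring in $w$ or $w'$ then form a uniform point of a box $Q$ of dimension $q\le2pN_k$. This box is the product of the cubes $R_kV$ for the new letters and the cubes $x_{\bar a}+\varepsilon_kV$ for the old letters.

Take $y$ from Lemma 7.2 with $R=R_k$. Let $P$ be a coordinate of the map $w'(\cdot)w(\cdot)^{-1}$ such that $|P(y)|\ge c_0R_k$. It is a polynomial of degree at most $s$.

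Suppose $k\ge2$. Let $y^0\in Q$ be obtained from $y$ by replacing the value of each old letter $a$ by $x_{\bar a}$. Then $\|y-y^0\|\le3R_{k-1}$. So an initial part of the segment from $y^0$ to $y$, of relative length $\varepsilon_k/(3R_{k-1})$, lies in $Q$. Inequality (3.3) in dimension one gives
$$\sup_Q|P|\ge c_0R_k\Big(\frac{\varepsilon_k}{12R_{k-1}}\Big)^s=c_0\,12^{-s}R_k\,R_{k-1}^{-s(2s+1)} .$$
Since $R_{k-1}\le R_k^{1/\Lambda}$ and $\Lambda\ge4s(2s+1)$, we obtain $\sup_Q|P|\ge3R_k^{1/2}$ for large $A$. The same bound holds for $k=1$, because then $y\in Q$.

Now apply (3.3) on $Q$ with $E=\{|P|\le3\}\cap Q$. The probability that (7.3) fails is at most
$$8pN_k\,R_k^{-1/(2s)} .$$
There are at most $(2kB^k+1)^{2N_k}\le\exp(C_\Lambda k^2\Lambda^k)$ pairs of simple words of rank $k$, where $C_\Lambda$ does not depend on $A$. The total probability of failure is therefore at most
$$\sum_{k\ge1}8pN_k\exp\Big(\big(C_\Lambda-\tfrac A{2s}\big)k^2\Lambda^k\Big),$$
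which is less than $1/2$ for large $A$. ∎

From now on we fix a realization of $(U_a)$ for which (H1) and (7.3) hold.

### 7.3. Typical trajectories

Call an infinite sequence of labels *good* if, for every $k\ge1$, the following conditions hold:

- (a) at least one of its first $N_k$ labels has level greater than $k$;
- (b) its first $N_k$ labels have pairwise distinct strings $(\omega_1,\dots,\omega_k)$.

A sequence of independent random labels fails to be good with probability at most
$$\sum_{k\ge1}\Big((1-\Lambda^{-k})^{N_k}+N_k^2B^{-k}\Big)\le\sum_{k\ge1}\Big(e^{-k-3}+(k+3)^2\Lambda^{-k}\Big).$$
Our choice of $\Lambda$ is made so that this is at most $1/4$.

Let $\mathcal W$ be the set of finite initial segments of good sequences, including the empty one. For $W=(\tau_1,\dots,\tau_n)$, write $[W]=x_{\tau_1}\cdots x_{\tau_n}$.

**Proposition 7.2.** *For all $W,W'\in\mathcal W$, the norm of $[W'][W]^{-1}$ does not belong to $[1,2]$.*

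*Proof.* We prove by induction on $k$ that if all labels of $W$ and $W'$ have level at most $k$, then
$$\|[W'][W]^{-1}\|\le1-2^{-k}\qquad\text{or}\qquad\|[W'][W]^{-1}\|\ge2+2^{-k}.$$
For $k=0$ both segments are empty, and the first inequality holds.

Let $k\ge1$. By (a), both segments have length less than $N_k$. By (b), replacing each label $\tau$ by the signed letter $(\tau|k)^\varsigma$ turns them into simple words $w,w'$ of rank $k$. By (3.1), (7.1) and (7.2), making this replacement in any set of the factors changes $[W'][W]^{-1}$ by at most $2^{-k}$ in norm.

If $w$ and $w'$ have different tails, we replace all the factors. Then (7.3) gives a norm at least $3-2^{-k}\ge2+2^{-k}$.

If the tails are equal, we replace only the factors belonging to the tails, which then cancel. What remains is $[W_1'][W_1]^{-1}$, where $W_1$ and $W_1'$ are the parts preceding the tails. They belong to $\mathcal W$, and their labels have level at most $k-1$. The induction hypothesis, with the error $2^{-k}$, gives the claim. ∎

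## 8. Proofs of the main results

*Proof of Theorem 1(i).* Let $f$ be bounded, continuous and harmonic. For every test kernel $u$ and every $\zeta\in C_c(G)$, Proposition 4.2 gives
$$\int\zeta\,(u*f)=\int(u*\zeta*\mu^n)\,f\longrightarrow0 .$$
Thus $K_r*f$ does not depend on $r$. Letting $r\to\infty$, we see that it equals $f$. For $z\in Z$ we then have
$$|f(zg)-f(g)|\le\|f\|_\infty\,\|K_r(\cdot+z)-K_r\|_1,$$
and the right-hand side tends to zero as $r\to0$. So $f$ is a harmonic function on $G/Z$. Hypotheses (H1) and (H2) pass to this quotient, and induction on $s$ finishes the proof. ∎

*Proof of Theorem 1(ii).* Take the measure $\mu$ of Section 7. Fix $g_0\in G$ with $\|g_0\|=3/2$. Choose an open neighborhood $O$ of $e$ such that $1<\|y'^{-1}g_0y\|<2$ for all $y,y'\in O$. The set
$$\mathcal O=\bigcup_{W\in\mathcal W}O\,[W]$$
is open. It is disjoint from $g_0\mathcal O$. Indeed, $g_0y[W]=y'[W']$ would give $[W'][W]^{-1}=y'^{-1}g_0y$, contrary to Proposition 7.2.

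Define
$$h(g)=\mathbb P\big(gS_n\in\mathcal O\text{ for all large }n\big).$$
This function is bounded and Borel, and it is harmonic by the Markov property. We realize the increments as $X_i=x_{\tau_i}$ with independent random labels. When the sequence $(\tau_i)$ is good, the walk started in $O$ stays in $\mathcal O$ forever, and the walk started in $g_0O$ stays in $g_0\mathcal O$ forever. Hence $h\ge3/4$ on $O$ and $h\le1/4$ on $g_0O$.

Let $\zeta$ be a smooth probability density with compact support in $O\cap g_0Og_0^{-1}$. Then
$$f(g)=\int\zeta(y)h(yg)\,dy$$
is bounded, smooth and harmonic, with $f(e)\ge3/4$ and $f(g_0)\le1/4$. The remaining assertions are those of Lemma 7.1. ∎

*Proof of Corollary 1.1.* For $s\ge3$, use Theorem 1(ii). The case $s=1$ is the theorem of [4]. For $s=2$, Proposition 4.2 holds without (H2). As in the proof of Theorem 1(i), bounded continuous harmonic functions then descend to the abelian group $G/Z$, where [4] applies. ∎

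*Proof of Theorem 2.* Suppose that $s\ge2$. We show that every $\nu\in\mathcal H$ is $Z$-invariant.

Fix $\zeta\in C_c(G)$ with $\zeta\ge\mathbf 1_V$. The set $\{\nu\in\mathcal H:\int\zeta\,d\nu=1\}$ is a base of the cone $\mathcal H$. It is vaguely compact, by Lemma 5.1 and the compactness of $\operatorname{supp}\mu$. By the Krein–Milman theorem, we may assume that $\nu$ spans an extremal ray.

Let $\nu^*=\int_Ze^{-c_1\|z\|^{2/3}}z\nu\,dz$, which belongs to $\mathcal H$. Proposition 6.1 and (3.4) give
$$|z\nu-\nu|\le C\|z\|\,\nu^*\qquad\text{for }z\in Z,\ \|z\|\le1 .$$
Thus the minimum $\nu\wedge z\nu$ is at least $\nu-C\|z\|\nu^*$.

The measures $A\mapsto\int(\nu\wedge z\nu)(Ax)\,\mu^n(dx)$ decrease with $n$ to some $\nu'\in\mathcal H$. This limit satisfies
$$\nu-C\|z\|\nu^*\le\nu'\le\nu\wedge z\nu .$$
For small $z$ we have $\nu'(V)>0$. Both $\nu$ and $z\nu$ are extremal, so both are proportional to $\nu'$. Hence $z\nu=t\nu$ for some $t>0$.

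By Lemma 5.1 and (3.2),
$$t^j\le e^{C(1+|z^j|)}=e^{O(|j|^{1/2})}\qquad\text{as }j\to\pm\infty ,$$
so $t=1$. Small elements generate $Z$, and therefore $\nu$ is $Z$-invariant.

It follows that every nonnegative continuous harmonic function descends to $G/Z$, where (H3) still holds. By induction, it descends to $G/[G,G]=\mathbb R^d$. There, Deny's theorem [6] states that for a law whose support generates a dense subgroup, such a function is a mixture of the exponentials $e^{a\cdot x}$ with $\varphi(a)=1$. ∎

## References

[1] Bénard, T. and Breuillard, E. (2023). Local limit theorems for random walks on nilpotent Lie groups. arXiv:2304.14551.

[2] Benoist, Y. (2021). Positive harmonic functions on the Heisenberg group II. *J. Éc. polytech. Math.* **8** 973–1003.

[3] Brudnyi, Yu. A. and Ganzburg, M. I. (1973). On an extremal problem for polynomials in $n$ variables. *Math. USSR Izv.* **7** 345–356.

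[4] Choquet, G. and Deny, J. (1960). Sur l'équation de convolution $\mu=\mu*\sigma$. *C. R. Acad. Sci. Paris* **250** 799–801.

[5] Conze, J.-P. and Guivarc'h, Y. (1974). Propriété de droite fixe et fonctions propres des opérateurs de convolution. In *Théorie du potentiel et analyse harmonique. Lecture Notes in Math.* **404**. Springer, Berlin.

[6] Deny, J. (1960). Sur l'équation de convolution $\mu=\mu*\sigma$. *Séminaire Brelot–Choquet–Deny* **4**, exposé 5.

[7] Dynkin, E. B. and Malyutov, M. B. (1961). Random walk on groups with a finite number of generators. *Soviet Math. Dokl.* **2** 399–402.

[8] Foley, R. D. and McDonald, D. R. (2005). Bridges and networks: Exact asymptotics. *Ann. Appl. Probab.* **15** 542–586.

[9] Frisch, J., Hartman, Y., Tamuz, O. and Vahidi Ferdowsi, P. (2019). Choquet–Deny groups and the infinite conjugacy class property. *Ann. of Math.* **190** 307–320.

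[10] Guivarc'h, Y. (1973). Croissance polynomiale et périodes des fonctions harmoniques. *Bull. Soc. Math. France* **101** 333–379.

[11] Hörmander, L. (1983). *The Analysis of Linear Partial Differential Operators I.* Springer, Berlin.

[12] Ignatiouk-Robert, I. and Loree, C. (2010). Martin boundary of a killed random walk on a quadrant. *Ann. Probab.* **38** 1106–1142.

[13] Jaworski, W. and Raja, C. R. E. (2007). The Choquet–Deny theorem and distal properties of totally disconnected locally compact groups of polynomial growth. *New York J. Math.* **13** 159–174.

[14] Margulis, G. A. (1966). Positive harmonic functions on nilpotent groups. *Soviet Math. Dokl.* **7** 241–244.

[15] Raugi, A. (2004). A general Choquet–Deny theorem for nilpotent groups. *Ann. Inst. H. Poincaré Probab. Statist.* **40** 677–683.
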